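# Dilute Bose gases in the canonical ensemble to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The canonical recursion formula for ideal bosons has recently been extended to first order in the interaction, without an error estimate. We construct a convergent expansion to all orders for $N$ bosons with a repulsive potential of scattering length $a$ in a Dirichlet box of side $L$. It holds when $Na/L$ lies below an $N$-independent constant, uniformly through Bose-Einstein condensation, and it includes the statistics of the ground-state occupancy. Its first order gives an explicit, positive recursion scheme with a sharp error bound, which corrects the occupancy formula proposed earlier. Below the critical temperature we prove that the variance of the occupancy is of order $N^{4/3}+(Na/L)^2N^{5/3}$, and that its distribution is Gaussian for $Na/L\gg N^{-1/6}$. First-order theory misses both effects.

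## I. Introduction

Fluctuations of the number of condensed atoms have become measurable [1], and their description requires an ensemble with fixed particle number [2]. For ideal bosons, the cycle decomposition of permutations leads to an exact recursion for the canonical partition function and the ground-state occupancy [3–5]. In a three-dimensional box, this occupancy has a variance of order $N^{4/3}$ and a non-Gaussian limit law [6]. Interactions have mostly been included within the Bogoliubov approximation [7,8].

Soares, Pelster, and Gammal [9], building on work of Glaum, added the Hartree and Fock diagrams to the recursion. They resummed the result and read off occupancy cumulants for a box with Dirichlet walls. This leaves open whether the expansion can be continued to a convergent one, how large the neglected terms are, and whether the resummed weights give the true occupancy distribution.

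The rigorous results known to us do not settle these questions. At temperatures comparable to the critical one, counting statistics have been derived for the grand-canonical gas on a torus with a mean-field interaction [10,11]. In the Gross-Pitaevskii regime, where $Na/L$ is fixed and the potential has short range, condensation and the leading interaction energy are known at such temperatures [12,13], and a central limit theorem is known at zero temperature [14]. Those works need no smallness of the coupling, but they provide no convergent series. Ginibre's loop expansion [15] converges at small fugacity, which excludes condensation. The loop vertex expansion of Ref. [16] reaches the Gross-Pitaevskii regime only in the limit of vanishing temperature.

Here we obtain a convergent expansion in the Gross-Pitaevskii regime at small coupling, below, at, and above the critical temperature. The idea is to cut the Feynman cycles into pieces that are long enough to diffuse across the box, and to expand in collisions between these pieces. Cutting paths into time intervals is familiar from Ref. [17], and expanding in labelled objects at fixed particle number from Ref. [18]. We also use the results of Penrose [19] and of Kotecký and Preiss [20]. The new ingredients are a bound on multiple collisions and the control of the permutation sum when macroscopic cycles are present.

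Section II provides the required properties of the ideal gas. In Sect. III we derive the expansion (Results 1 and 2) and evaluate its first order with an error bound (Result 3). Section IV gives the explicit recursion for the box and the fluctuations below the critical temperature (Result 4). Two estimates are proved in the appendices.

## II. Non-interacting canonical ensemble

We set $\hbar=2M=k_{\rm B}=L=1$. Let $h=-\Delta-3\pi^2$ on the unit cube with Dirichlet conditions. Its eigenfunctions obey $|\varphi_\nu|\le\sqrt8$, and its eigenvalues are $e_0=0$ and $e_\nu\ge3\pi^2$ for $\nu\neq0$. We write $P=|\varphi_0\rangle\langle\varphi_0|$ and

$$H_N=\sum_{p=1}^N h_p+\sum_{p<q}v(\mathbf x_p-\mathbf x_q).\tag{1}$$

Throughout we assume $\beta\le1$. This excludes only temperatures below about one thirtieth of the lowest excitation energy.

### A. Partition function

Fix a finite set of modes that includes $\varphi_0$, and let $B$ be a complex matrix on their span. The positive constants $c$ (small) and $C$ (large) depend only on this set and may change from line to line. We study the bosonic trace

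$$Z_N(B)=\mathrm{Tr}\Big[e^{\beta\sum_pB_p}\,e^{-\beta H_N}\Big].\tag{2}$$

For $B=0$ this is the partition function. For $B=sP$ it generates the occupancy $n_0$ of $\varphi_0$, with cumulants $\kappa_m=\beta^{-m}\partial_s^m\ln Z_N(sP)|_{s=0}$.

Put $W=e^{\beta B}$, $A=We^{-\beta h}$, and $\theta_k(B)=\mathrm{Tr}A^k$. For $v=0$ the usual recursion reads

$$Z_N^{(0)}(B)=\frac1N\sum_{k=1}^N\theta_k(B)\,Z^{(0)}_{N-k}(B),\qquad Z_0^{(0)}=1 .\tag{3}$$

We omit the argument when $B=0$. Then $\theta_k=1+\xi_k=\vartheta_k^3$ with $\vartheta_k=\sum_{n\ge1}e^{-\pi^2k\beta(n^2-1)}$, so

$$\xi_k\le C(k\beta)^{-3/2}e^{-2k\beta},\qquad \theta_k\asymp1+(k\beta)^{-3/2},\tag{4}$$

where $\asymp$ denotes bounds in both directions up to constants.

The operator $A$ differs from $e^{-\beta h}$ only on the chosen modes. There $(A-1)/\beta$ is an $O(\|B\|)$ perturbation of a bounded diagonal matrix with a uniform gap below its simple eigenvalue $0$. For $\|B\|\le c$, therefore, $A$ has a leading eigenvalue $\lambda=1+O(\beta\|B\|)$, and

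$$\|A^k\|\le C|\lambda|^k,\qquad|\theta_k(B)|\ge c|\lambda|^k\theta_k .\tag{5}$$

The last bound holds for large $k\beta$ because $\lambda^k$ dominates the trace. For bounded $k\beta$ it follows from $|\theta_k(B)-\theta_k|\le Ck\beta\|B\|$.

### B. Averages over permutations

Let $\mathbb E$ average over permutations $\pi$ with weights proportional to $\prod_{\rm cycles}\theta_k$, and put $b=\lceil1/\beta\rceil$. We call a function $H$ of the cycle type *$\chi$-regular* if it has two properties:

- **(R1)** It changes by at most $\chi(1+\beta\ell)$ when cycles of total length $\ell$ are deleted or added and one further cycle is resized to keep $N$ fixed. That cycle may be empty before or after.
- **(R2)** It changes by at most $\chi e^{-\beta k/2}$ when two cycles of lengths $k'\ge k\ge2b$ are merged.

We show that every such function obeys, for all $N$ and $\beta\le1$,

$$\mathbb E\exp\big(c|H-\mathbb EH|/\chi\big)\le C.\tag{6}$$

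It suffices to treat real $H$ and $\chi=1$. According to $\theta_k=1+\xi_k$, label each cycle as a ground cycle or an excited cycle. Let $x_k$ count the excited cycles of length $k$, and let $S=\sum_kkx_k$. Given $x$, the ground cycles form a uniform permutation of $N-S$ elements. Moreover, $N-S$ has the law of $n_0$.

Let $H^*(x)$ be the value of $H$ when the ground cycles are joined into one. Merge those with $k\ge2b$ into the longest by (R2), and absorb all others at once by (R1). This gives

$$|H-H^*(x)|\le C\Big(1+\sum_{\text{ground cycles}}y_k\Big),\qquad y_k=\beta k\,e^{-\beta k/2}.\tag{7}$$

The factorial moments of the cycle counts of a uniform permutation are at most those of independent Poisson variables with means $1/k$. The sum in (7) thus has an exponential moment of at most $\exp\sum_k(e^{y_k}-1)/k\le C$.

By (R1), $H^*$ differs by at most $1$ from

$$\tilde H(x)=\min_{x':\,S(x')\le N}\Big[H^*(x')+\sum_k\beta k|x_k-x_k'|\Big],$$

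which changes by at most $\beta k$ when $x_k$ changes by one. Hence (6) follows if, for every function with this Lipschitz property, there is a number $\bar H$ with

$$\mathbb E\,e^{|\tilde H-\bar H|}\le C.\tag{8}$$

Define $\mu>0$ by $e^{-\beta\mu}=Z^{(0)}_{N-1}/Z^{(0)}_N$. The law of $x$ is that of independent Poisson variables with means $\bar x_k=e^{-k\beta\mu}\xi_k/k$, multiplied by the density $e^{-\beta\mu(N-S)}\mathbf 1_{S\le N}/p_*\le1/p_*$. Here $(1-e^{-\beta\mu})p_*$ is the grand-canonical probability of $N$ particles at chemical potential $-\mu$.

As a convolution of geometric sequences, $Z_j^{(0)}$ is log-concave in $j$, so $N$ is a most probable particle number. By (4), the variance of the particle number is at most $(1-e^{-\beta\mu})^{-2}+C\beta^{-2}$. Chebyshev's inequality then yields $p_*\ge c/(1+\mu)$.

For a Poisson variable $x$ of mean $\bar x$ and a function $f$ with Lipschitz constant $l$, comparison with an independent copy $x'$ gives

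$$\langle e^{\tau(f-\langle f\rangle)}\rangle\le\langle\cosh\tau l(x-x')\rangle=e^{2\bar x(\cosh\tau l-1)}.$$

We apply this to one $x_k$ after another, with $\tau=(1+\mu)^{1/4}$ and $\bar H$ the Poisson mean of $\tilde H$. By (4),

$$\ln\langle e^{\pm\tau(\tilde H-\bar H)}\rangle\le C\tau^2\int_0^\infty t^{-1/2}e^{-(2+\mu-\tau)t}\,dt\le C .$$

Jensen's inequality now bounds the left side of (8) by $(C/p_*)^{1/\tau}$, which is bounded uniformly in $\mu$. This proves (8) and (6).

## III. Interacting canonical ensemble theory

Let $v\ge0$ be radial and bounded, with range $R$. No constant will depend on $\sup v$. The small parameter is

$$\varepsilon=\|v\|_1\max(N,\beta^{-3/2}),\qquad \|v\|_1=\int v\,d\mathbf x.\tag{9}$$

For a given atomic potential of any strength, $\varepsilon\asymp Na/L$ at all temperatures up to a fixed multiple of the critical one.

### A. Partition function

In the Feynman-Kac representation of (2), particle $p$ is a Brownian *segment* $\omega_p:[0,\beta]\to(0,1)^3$. Its end is joined to the start of segment $\pi(p)$ by the kernel of $W$. Hence

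$$Z_N(B)=Z_N^{(0)}\;\mathbb E\Big[Y_\pi(B)\Big/\prod_{\rm cycles}\theta_k\Big],\tag{10}$$

where $Y_\pi(B)$ is the path integral of $\exp(-\sum_{p<q}u_{pq})$, with $u_{pq}=\int_0^\beta v(\omega_p(\tau)-\omega_q(\tau))\,d\tau$.

A cycle of length $k<2b$ is called a *closed strand*. Every longer cycle is cut into *open strands* of at least $b$ and fewer than $2b$ consecutive segments. All estimates hold for any such cutting. By default, every strand of a cycle except the last has $b$ segments. Strand $i$ has $m_i$ segments and duration $t_i=\beta m_i<4$. Open strands have $t_i\ge1$, and $\sum_it_i=\beta N$.

Let $U_{ij}$ be the sum of $u_{pq}$ over the pairs between strands $i$ and $j$, or within strand $i$ if $i=j$. With $f_{ij}=e^{-U_{ij}}-1$, define

$$\Psi_z=\prod_i(1+zf_{ii})\sum_{\mathcal G}z^{\mathrm{rank}\,\mathcal G}\prod_{ij\in\mathcal G}f_{ij}.\tag{11}$$

The sum runs over all simple graphs on the strands, and the rank is the number of vertices minus the number of components. Since $\Psi_1$ is the Boltzmann factor, the path integral $Y_\pi(z,B)$ of $\Psi_z$ interpolates between the ideal gas at $z=0$ and the interacting gas at $z=1$.

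Consider a forest $\mathcal T$ on the strands, with degrees $d_i$, and a set $\mathcal S$ of strands. Let $[\![\cdot]\!]$ integrate over the strands touched by $\mathcal T$ or $\mathcal S$, using the absolute value of their path measure. In this integral consecutive strands stay joined, free ends are integrated over the box, and each closed strand is divided by $|\theta_{m_i}(B)|$. Appendix A proves

$$\Big[\!\!\Big[\prod_{ij\in\mathcal T}U_{ij}\prod_{i\in\mathcal S}U_{ii}\Big]\!\!\Big]\le\prod_{ij\in\mathcal T}\frac{C\varepsilon t_it_j}{\beta N}\;\prod_{i\in\mathcal S}C\varepsilon t_i\;\prod_id_i!\,.\tag{12}$$

Now multiply out (11). A closed strand without any bond $f$ contributes $\theta_{m_i}(B)$. An open strand without any bond contributes $A^{m_i}=P+D_i$, and we expand this sum too. Since $t_i\ge1$, we have for small $\|B\|$

$$|D_i(\mathbf x,\mathbf y)|\le8\xi_{m_i}+C\|B\|\le\eta:=10^{-3}.$$

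Call a strand *active* if it carries a bond or a factor $D_i$. The active strands split into *polymers* $X$, which are connected through bonds and through adjacency along cycles. Because $P$ has rank one, the path integral factorizes:

$$Y_\pi(z,B)=\prod_{i\ \rm closed}\theta_{m_i}(B)\sum_{\{X\}}\prod_X\zeta(X).\tag{13}$$

The sum runs over families of disjoint, non-adjacent sets. The activity $\zeta(X)$ collects all terms in which $X$ is a polymer, divided by the traces of its closed strands.

For $-1\le f\le0$, Penrose's inequality [19] bounds the modulus of a sum of $\prod f$ over connected graphs by the sum of $\prod|f|$ over spanning trees. Apply it to each component of $\mathcal G$, and use $|f|\le U$ and $\int\varphi_0\le1$. Then $|\zeta(X)|$ is bounded by a sum of right-hand sides of (12), with a factor $|z|$ for each bond and a factor $\eta$ for each $D_i$.

Let $|z|\varepsilon\le c$. A bond from $i$ to $j\ne i$ then costs at most $\eta^2\min(1,t_i)\,t_j/\beta N$, and a bond $f_{ii}$ costs at most $\eta\min(1,t_i)$. So every active strand receives a factor $\eta$. Complete $\mathcal T$ to a rooted spanning tree of $X$ by adjacency links, and give every strand an extra weight $e^2$.

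Each strand has three possible states: it carries $D_i$, or it is bonded with or without $f_{ii}$. It has at most two children through adjacency. It has $d$ unordered children through bonds, each summed with $\sum_jt_j/\beta N=1$. If $x$ bounds the sum over trees up to some height, the sum up to the next height is therefore at most

$$3e^2\eta\,(1+x)^2\sum_{d\ge0}\frac{(d+1)!}{d!}x^d=3e^2\eta\,\frac{(1+x)^2}{(1-x)^2}.$$

This is below $1/3$ for $x\le1/3$. A closed root $i$ must carry a bond, which leaves an unused factor $\min(1,t_i)$. We conclude that

$$\sum_{X\ni i}|\zeta(X)|\,e^{2|X|}\le\tfrac13\min(1,t_i).\tag{14}$$

The Kotecký-Preiss theorem [20] states the following. Suppose that $\mathsf a,\mathsf d\ge0$ and that, for every $X$, the sum of $|\zeta(X')|e^{\mathsf a(X')+\mathsf d(X')}$ over the polymers incompatible with $X$ is at most $\mathsf a(X)$. Then the polymer sum is the exponential of a sum of cluster terms, each depending only on the activities in its cluster. The moduli of the terms incompatible with $X$, weighted by $e^{\sum\mathsf d}$, add up to at most $\mathsf a(X)$.

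Only open strands have neighbours, and they have at most two. So (14) verifies the hypothesis with $\mathsf a(X)=\sum_{i\in X}\min(1,t_i)$ and $\mathsf d(X)=|X|$. Let $\Phi_X$ be the sum of the clusters with union $X$. Add $\ln[\theta_k(B)/\theta_k]$ to it if $X$ is a single closed strand, and $-\ln\theta_k$ if $X$ is one entire cut cycle. With (4) we obtain

$$\frac{Y_\pi(z,B)}{\prod\theta_k}=e^{F_\pi(z,B)},\qquad F_\pi=\sum_X\Phi_X,\qquad\sum_{X\ni i}|\Phi_X|\,e^{|X|}\le C\min(1,t_i).\tag{15}$$

The term $\Phi_X$ depends on $\pi$ only through the lengths of the strands in $X$ and the way they are joined to each other. The function $F_\pi$ is analytic, vanishes at $z=0$, $B=0$, and is bounded by $C\beta N$. Cauchy's estimate on the disc $|z|\le c/\varepsilon$ gives the first result.

**Result 1.** *For $\varepsilon\le c$, $\|B\|\le c$, all $N$, and every permutation $\pi$,*

$$Y_\pi(B)=\prod_{\rm cycles}\theta_k\;\exp\sum_{m=0}^\infty F_{\pi,m}(B),\qquad|F_{\pi,m}(B)|\le C\beta N(C\varepsilon)^m .\tag{16}$$

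Here $F_{\pi,m}$ is the coefficient of $z^m$ in $F_\pi$. For $m\ge1$ it is a finite combination of ideal-gas averages, each with bonds on at most $2m$ strands.

### B. Sum over permutations

The exponent in (16) is complex and can be large, so cancellations in (10) must be excluded. We show that $F_\pi$ is regular.

For (R1), remove from both permutations the cycles that differ, together with the last $O(1+\beta\ell)$ strands of the resized cycle. What remains is the same system of strands. All $\Phi_X$ that avoid the removed strands cancel in the difference. By (15), the others add up to at most $C(1+\beta\ell)$.

For (R2), let the shorter cycle have strands $1,\dots,r$ and the longer one $1',2',\dots$. Merge them by exchanging the successors of their last strands, and keep all cuts. Suppose that a set $X$ omits both $j$ and $j'$ for some $j<r$. Take the smallest such $j$ and swap $i\leftrightarrow i'$ for all $i<j$. This is an involution on such sets, and it maps $X$ before the merger to an isomorphic set after the merger. Hence their terms cancel. Every other $X$ contains $1$ or $1'$ and has $|X|\ge r-1\ge\beta k/2-2$. By (15), these terms add up to at most $Ce^{-\beta k/2}$.

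Both bounds hold on the whole domain $|z|\le c/\varepsilon$, $\|B\|\le c$. The values of $F_\pi$ at $z=0$ and $z=1$ do not depend on the cutting. The Schwarz lemma therefore shows that $F_\pi(0,B)$ is $C\|B\|$-regular and that

$$\Delta_\pi=F_\pi(1,B)-F_\pi(0,B)$$

is $C\varepsilon$-regular. After decreasing $c$, Eq. (6) gives for $F=F_\pi(1,B)$

$$\mathbb E\,\big|e^{F-\mathbb EF}-1\big|\le\tfrac12.\tag{17}$$

In particular $\mathbb E|e^F|\le3|\mathbb Ee^F|$, so a small uniform error in $F$ produces a comparable relative error in $Z_N(B)$.

**Result 2.** *For $\varepsilon\le c$ and $\|B\|\le c$, the function $Z_N(B)$ has no zeros, and $|\ln[Z_N(B)/Z_N^{(0)}]|\le C\beta N$. Whenever $\beta N(C\varepsilon)^{K+1}\le c$,*

$$\Big|\ln\frac{Z_N(B)}{Z_N^{(0)}}-\ln\mathbb E\exp\sum_{m=0}^KF_{\pi,m}(B)\Big|\le C\beta N(C\varepsilon)^{K+1}.\tag{18}$$

By Cauchy's estimate in $B$, the truncations converge geometrically for all cumulants as well as for the free energy.

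The proof also gives a condition under which the ordinary series of Feynman diagrams converges. Let $v$ be complex, with $\varepsilon'=N\sup|v|\le c$. Then $|U_{ij}|\le\varepsilon't_it_j/\beta N$ replaces (12). The additional factors $1+f$ in Penrose's tree identity cost at most $e^{4\varepsilon'}$ per bonded strand. Thus $\ln Z_N(B)$ is analytic in the coupling constant for $N\sup|v|\le c$. For an atomic potential this condition fails, and we use the expansion in strands.

### C. Ground-state occupancy and cumulants

Let $\mathbb E_B$ average over $\pi$ with the complex weights $\prod\theta_k(B)$. By (6), its density with respect to $\mathbb E$ is bounded in $L^2$. Since $\Delta_\pi$ is $C\varepsilon$-regular and bounded by $C\varepsilon\beta N$, expanding around $\mathbb E\Delta_\pi$ and using (16) yields

$$\ln\frac{Z_N(B)}{Z_N^{(0)}(B)}=\ln\mathbb E_Be^{\Delta_\pi}=\mathbb E_BF_{\pi,1}+O(\varepsilon^2\beta N).\tag{19}$$

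By (11), $F_{\pi,1}=\sum_{i\le j}\langle f_{ij}\rangle_\pi$, where the brackets denote the normalized ideal path integral for given $\pi$ and $B$. Let $e,e'$ run over the segment pairs in $U_{ij}$. Then

$$\Big|f_{ij}-\sum_e(e^{-u_e}-1)\Big|\le\sum_{e\ne e'}u_eu_{e'}.$$

The other strands of the cycles concerned integrate to kernels $A^l$ with $l\beta\ge1$, which are bounded by $C|\lambda|^l$. So (5) gives $|\langle\cdot\rangle_\pi|\le C[\![\,|\cdot|\,]\!]$. Appendix A shows that the second pair costs a further factor $C\varepsilon$ in (12). Hence

$$F_{\pi,1}=\sum_{p<q}\langle e^{-u_{pq}}-1\rangle_\pi+O(\varepsilon^2\beta N).\tag{20}$$

The segments $p,q$ either lie on two cycles of lengths $l,l'$ (Hartree channel) or divide one cycle into parts of lengths $l,l'$ (Fock channel). Introduce the propagator with $l$ windings,

$$G_l(\tau)=e^{-\tau h}A^{l-1}We^{-(\beta-\tau)h}.\tag{21}$$

Put $g=8\pi a$ and $\delta=[(R+\|v\|_1)/\sqrt\beta]^{1/2}$, and assume $\delta\le1/2$. Appendix B shows that in both channels the unnormalized contribution of the pair is

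$$-g\int_0^\beta d\tau\int d\mathbf x\;G_l(\tau;\mathbf x,\mathbf x)\,G_{l'}(\tau;\mathbf x,\mathbf x)+O\big(\delta\beta\|v\|_1|\lambda|^{l+l'}\theta_l\theta_{l'}\big).\tag{22}$$

Divide by $\theta_l(B)\theta_{l'}(B)$ or by $\theta_{l+l'}(B)$, respectively. By (4) and (5), the error becomes $O(\delta\beta\|v\|_1)$ or $O(\delta\beta\|v\|_1\theta_{\min(l,l')})$. Its sum over all pairs is $O(\delta\beta\|v\|_1(N^2+N\beta^{-3/2}))=O(\varepsilon\delta\beta N)$.

For given $l,l'$, the ordered pair $p,q$ and the other particles on its cycles can be labelled in $N!/(N-l-l')!$ ways. The remaining particles contribute $(N-l-l')!\,Z^{(0)}_{N-l-l'}(B)$. The two channels cancel the factor $1/2$ for unordered pairs, so the main terms average to

$$\mathcal L_N(B)=-g\sum_{\substack{l,l'\ge1\\ l+l'\le N}}\frac{Z^{(0)}_{N-l-l'}(B)}{Z_N^{(0)}(B)}\int_0^\beta d\tau\int d\mathbf x\;G_l(\tau;\mathbf x,\mathbf x)\,G_{l'}(\tau;\mathbf x,\mathbf x).\tag{23}$$

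**Result 3.** *For $\varepsilon\le c$, $\|B\|\le c$, and $\delta\le1/2$,*

$$\ln Z_N(B)=\ln Z_N^{(0)}(B)+\mathcal L_N(B)+O\big(\varepsilon(\varepsilon+\delta)\beta N\big).\tag{24}$$

*Consequently, for every $m\ge1$,*

$$\Big|\kappa_m-\kappa_m^{(0)}-\beta^{-m}\partial_s^m\mathcal L_N(sP)\big|_{s=0}\Big|\le m!\,(C/\beta)^m\,\varepsilon(\varepsilon+\delta)\beta N .\tag{25}$$

At $B=0$, the product $Z_N^{(0)}\mathcal L_N$ is the Hartree-Fock term of Ref. [9]. Equation (24) proves that this term exponentiates and that its coupling is the full scattering length.

## IV. Results for dilute Bose gas in box trap

### A. Recursion formula

For $B=sP$ and $w=e^{\beta s}$, the recursion (3) holds with $\theta_k(B)=\vartheta_k^3+w^k-1$, and $G_l=e^{-l\beta h}+(w^l-1)P$. The product of two squared one-dimensional modes has the integral $1+\delta_{nn'}/2$. Thus the right side of (24), without its error term, gives

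$$Z_N(w)\approx Z_N^{(0)}(w)\exp\Big[-\beta g\sum_{l+l'\le N}I_{l,l'}(w)\,\frac{Z^{(0)}_{N-l-l'}(w)}{Z^{(0)}_N(w)}\Big],\tag{26}$$

$$I_{l,l'}(w)=\big(\vartheta_l\vartheta_{l'}+\tfrac12\vartheta_{l+l'}\big)^3+(w^l-1)\big(\vartheta_{l'}+\tfrac12\big)^3+(w^{l'}-1)\big(\vartheta_l+\tfrac12\big)^3+\tfrac{27}8(w^l-1)(w^{l'}-1).\tag{27}$$

This expression is positive for $w>0$. Given the $\vartheta_k$, it requires $O(N^2)$ operations, as in the ideal gas.

It differs from the occupancy formula of Ref. [9] already at first order. There the weight of having at least one of two particles in the ground state is $\theta_1$, independent of $g$. Summing the Boltzmann factors of these states gives instead

$$\theta_1-\beta g\big[2(\vartheta_1+\tfrac12)^3-\tfrac{27}8\big]$$

to first order, in agreement with (27). The counting variable has to be inserted into both lines of each diagram.

### B. Statistical properties below the critical temperature

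Fix the ratio $T/T_c^{(0)}\in(0,1)$, where $T_c^{(0)}=4\pi[N/\zeta(3/2)]^{2/3}$. Assume $R+\|v\|_1\le K_0a$, which holds with an $L$-independent $K_0$ for any given potential. Constants may now also depend on $K_0$ and $T/T_c^{(0)}$. We take $N\ge C$ and $\alpha=Na\le c$.

Then $\beta\asymp N^{-2/3}$, $\varepsilon\asymp\alpha$, and $\beta N\delta\le C\sqrt\alpha$. The error in (24) is thus $O(\alpha^2\beta N+\alpha)$.

In the ideal gas, the occupancies $n_\nu$ with $\nu\ne0$ are independent geometric variables conditioned on $\sum n_\nu\le N$. Before conditioning, their variances add up to $O(\beta^{-2})$. The condition has probability at least $1/2$, and the mean $\bar N$ of $n_0$ is of order $N$. No value of $n_0$ has probability above $2(1-e^{-3\pi^2\beta})$. Together with (8), applied to $\tilde H=\beta S$, this gives

$$\kappa_2^{(0)}\ge c\beta^{-2},\qquad|\kappa_m^{(0)}|\le m!\,(C/\beta)^m\quad(m\ge2).\tag{28}$$

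Let $\langle\cdot\rangle_s$ be the ideal average with the additional weight $e^{\beta sn_0}$. By (8), its density is bounded in $L^2$ for $|s|\le c$.

We first derive upper bounds. In terms of occupancies, (23) reads $\mathcal L_N(sP)=-\beta\langle V\rangle_s$, where

$$V=g\sum_{\nu\ne\nu'}n_\nu n_{\nu'}\int\varphi_\nu^2\varphi_{\nu'}^2+\frac g2\sum_\nu n_\nu(n_\nu-1)\int\varphi_\nu^4 .$$

Moving one particle changes $V$ by at most $C\alpha$. Extend $V$ to all values of the excited occupancies with the same Lipschitz constant. The Efron-Stein inequality bounds its variance by $C\alpha^2\beta^{-2}$, and conditioning at most doubles this. Hence $|\mathcal L_N(sP)-\mathcal L_N(0)|\le C\alpha$, and (25) gives

$$|\kappa_m-\kappa_m^{(0)}|\le m!\,(C/\beta)^m(\alpha+\alpha^2\beta N).\tag{29}$$

For a lower bound, let $\varphi_*$ be the mode $(3,1,1)$, which has energy $e_*=8\pi^2$, and take

$$B=sP+y\big(|\varphi_0\rangle\langle\varphi_*|+|\varphi_*\rangle\langle\varphi_0|\big).$$

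All $Z_j^{(0)}(B)$ are even in $y$. Differentiating one factor $W$ in (21) at $y=0$ and summing over its position gives

$$\int_0^\beta\!d\tau\,\partial_yG_l(\tau;\mathbf x,\mathbf x)=\varphi_0\varphi_*\,w^l\,\frac{1-e^{-\beta s}}{s}\,\frac{2(1-e^{-\beta e_*})}{e_*}\,\frac{1-e^{-l\beta(e_*+s)}}{1-e^{-\beta(e_*+s)}}=\frac{2\beta\varphi_0\varphi_*w^l}{e_*+s}\big[1+O(\beta+e^{-l\beta})\big].$$

Also at $y=0$, integrating the sine modes gives

$$\int d\mathbf x\,\varphi_0\varphi_*G_{l}(\tau;\mathbf x,\mathbf x)=-\tfrac12(1-e^{-3\pi^2l\beta})(\vartheta_{l}+\tfrac12)^2-\tfrac98(w^{l}-1)=w^{l}\big[-\tfrac98+O(e^{-l\beta})\big].$$

Furthermore, $w^kZ^{(0)}_{N-k}(w)/Z^{(0)}_N(w)=\langle\mathbf 1_{n_0\ge k}\rangle_s$ is bounded. Its sum over $l,l'$, with $k=l+l'$, equals $\langle n_0(n_0-1)\rangle_s/2=\bar N^2/2+O(N/\beta)$. Inserting these three facts into (23) and (24), we find uniformly for $|s|\le c$

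$$\partial_y\ln Z_N(B)\big|_{y=0}=\frac{9g\beta\bar N^2}{4(e_*+s)}+O(\alpha+\alpha^2\beta N).\tag{30}$$

Therefore $|\partial_s\partial_y\ln Z_N|\ge c\alpha\beta N$ at the origin, while $\partial_y^2\ln Z_N\le C\beta N$ by Result 2. The Hessian at the origin is positive semidefinite, because its quadratic form is the variance of $\beta\sum_pB_p$. It follows that $\beta^2\kappa_2\ge c\alpha^2\beta N$. If $\alpha^2\beta N$ is below a small constant, (28) and (29) give $\beta^2\kappa_2\ge c$ instead. In all cases,

$$\sigma^2:=\beta^2\kappa_2\asymp1+\alpha^2\beta N.$$

By (28) and (29), the cumulants of order $m\ge2$ of $(n_0-\kappa_1)/\sqrt{\kappa_2}$ are at most $m!\,C^m\sigma^{2-m}$. Its characteristic function is thus $\exp[-u^2/2+O(|u|^3/\sigma)]$ for $|u|\le c\sigma$. Esseen's smoothing inequality [21] bounds the distance to the Gaussian distribution function by $C/\sigma$ plus the integral, over this interval, of the difference of the characteristic functions divided by $|u|$. That integral is also $O(1/\sigma)$.

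**Result 4.** *Under the assumptions of this subsection,*

$$\mathrm{Var}\,n_0\asymp N^{4/3}+\alpha^2N^{5/3},\tag{31}$$

$$\sup_x\Big|\mathrm{Prob}\Big(\frac{n_0-\kappa_1}{\sqrt{\kappa_2}}\le x\Big)-\int_{-\infty}^x\frac{e^{-u^2/2}}{\sqrt{2\pi}}\,du\Big|\le\frac{C}{\alpha N^{1/6}}.\tag{32}$$

For $\alpha\ll N^{-1/6}$, Eq. (29) shows that the cumulants of $\beta n_0$ approach those of the non-Gaussian ideal gas. For $\alpha\gg N^{-1/6}$ the law is Gaussian. First-order theory predicts a variance $O(N^{4/3})$, so at fixed $\alpha$ the error bound (25) is attained for $m=2$.

As in Ref. [9], $n_0$ counts the particles in the lowest box mode, which differs from the interacting condensate mode. Equation (31) therefore does not contradict the $N^{4/3}$ law predicted for the latter [7].

## V. Conclusions

We have obtained a convergent expansion for the canonical partition function and all occupancy cumulants of a dilute Bose gas in a box, uniformly through condensation. Its first order is the recursion scheme (26), with a controlled error. Below the critical temperature, the higher orders determine the size and the shape of the fluctuations once $Na/L\gg N^{-1/6}$.

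The method requires $Na/L$ to lie below a constant that we have not evaluated, and it does not cover hard cores. We therefore make no claim about the example of Ref. [9] with $Na/L\approx6$, or about the shift of the critical temperature in the thermodynamic limit.

## Appendix A: Derivation of the collision bound

**Gaussian domination.** Let $\mathsf p_t$ be the heat kernel of $\Delta$ on $\mathbb R^3$. In the box, $\mathsf p_1(\mathbf x-\mathbf y)\ge c$, so

$$|W(\mathbf x,\mathbf y)|\le\delta^{(3)}(\mathbf x-\mathbf y)+C\beta\,\mathsf p_1(\mathbf x-\mathbf y).$$

The second term inserts a non-interacting Brownian stretch of duration $1$. Summing over all insertions costs $(1+C\beta)^{m_i}\le C$ per strand. We close each run of consecutive strands that has free ends by one more such stretch. We then drop the walls, and bound the indicator of the box at one point of each loop by a multiple of the standard normal density.

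The mass of a resulting loop is at most $Ct_i^{-3/2}$ for any of its strands. For closed strands this is compensated by (4) and (5). So, at a cost $C$ per strand, $[\![\cdot]\!]$ becomes an expectation over independent centered Gaussian loops. Their Cameron-Martin norm per coordinate is $\|\phi\|^2=\frac12\int\dot\phi^2+\phi(0)^2$.

**Separation of scales.** Expanding the $U_{ij}$ in (12) selects $m=|\mathcal T|+|\mathcal S|$ segment pairs $e=(p,q)$ and times $\tau_e$. The pairs form a forest on the segments, with degrees $k_p$. We call $\omega_p(\tau_e)$ and $\omega_q(\tau_e)$ the *marks* of $e$. Let $\Sigma$ be the covariance matrix of one coordinate of their differences $\mathbf r_e$. Then

$$\Big\langle\prod_ev(\mathbf r_e)\Big\rangle\le\|v\|_1^m(\det\Sigma)^{-3/2}.$$

Call the ends of all segments and stretches *nodes*. Consecutive nodes are at least $\beta$ apart in time, so their inverse covariance is at most $2/\beta+1\le3/\beta$. Hence $\Sigma\ge\Sigma'$, where $\Sigma'$ refers to independent nodes of variance $\beta/3$ joined by Brownian bridges. Monotonicity of eigenvalues and Hadamard's inequality give

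$$\det\Sigma\ge\det(\beta+\Sigma)\,\frac{\det\Sigma'}{\det(\beta+\Sigma')}\ge c^m\det(\beta+\Sigma)\det(\Sigma'/\beta).\tag{A1}$$

**Short scales.** We claim that

$$\int_{[0,\beta]^m}\!d\tau\,\det(\Sigma'/\beta)^{-3/2}\le(C\beta)^m\prod_pk_p^{k_p/2}.\tag{A2}$$

Rescale to $\beta=1$. Up to a factor $C^m$, the integrand is the density of $(\mathbf r_e)$ at the origin. Condition on the nodes. Then $\mathbf r_e$ has mean $(1-\tau_e)\mathbf x_e+\tau_e\mathbf y_e$, where $\mathbf x_e$ and $\mathbf y_e$ are the differences of the initial and of the final nodes.

Order the pairs so that each contains a new segment. This shows that the conditional covariance has determinant at least $\prod_e2\tau_e(1-\tau_e)$. Each $\mathbf r_e$ is correlated with at most $k_e=k_p+k_q$ of the differences, so this covariance is also at most $\mathrm{diag}[4k_e\tau_e(1-\tau_e)]$. The resulting bound on the density factorizes, and each time integral is at most a constant times

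$$\int_0^1\frac{d\tau}{[\tau(1-\tau)]^{3/2}}\exp\Big[-\frac{|(1-\tau)\mathbf x_e+\tau\mathbf y_e|^2}{8k_e\tau(1-\tau)}\Big]\le\sqrt{8\pi k_e}\Big(\frac1{|\mathbf x_e|}+\frac1{|\mathbf y_e|}\Big).$$

Here we used $\mathbf x\cdot\mathbf y\ge-|\mathbf x||\mathbf y|$ and the variable $\tau/(1-\tau)$.

Expand the product over $e$, and separate initial from final nodes by the Cauchy-Schwarz inequality. Within each class the nodes are independent. Removing leaves, with $\sup_{\mathbf y}\langle|\mathbf x-\mathbf y|^{-2}\rangle\le C$, bounds the node average by $C^m$. Since $k_e\le2k_pk_q$, Eq. (A2) follows.

**Long scales.** We use conditional variances, as in the theory of local nondeterminism [22]. For any order of the pairs, $\det(\beta+\Sigma)\ge\prod_e(\beta+s_e)$, where $s_e$ is the variance of $r_e$ given the earlier differences. If a test path $\phi$ shifts $r_e$ by $\pm1$ and leaves the earlier differences fixed, then $s_e\ge\|\phi\|^{-2}$.

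Root the trees of $\mathcal T$ and list the strands so that parents precede children. For each strand, list first its internal pair, if it belongs to $\mathcal S$, and then the pair joining it to its parent. Let $\gamma_0$ be the distance along the loop between the marks of the internal pair, capped at $1$.

For a closed strand, a tent function gives $s_e\ge c\gamma_0$ for the internal pair. The constant path gives $s_e\ge1$ for the parent pair.

For an open strand, let $\gamma_-$ be the distance from its first mark back to the nearest mark of an earlier strand. Define $\gamma_+$ likewise, forward from its last mark, and cap both at $1/2$. For the internal pair, a tent at the better of its two marks gives $s_e\ge c\min(\gamma_0,\max\gamma_\pm)$. For the parent pair, take $\phi=1$ between the first and last marks of the strand, with linear ramps of lengths $\gamma_\pm$. This gives $s_e\ge c\min\gamma_\pm$. The strand thus contributes at least

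$$c\,(\beta+\gamma_0)(\beta+\gamma_-)(\beta+\gamma_+),$$

where the first factor is absent if there is no internal pair.

Open strands have duration at least $1$. So $\gamma_\pm<1/2$ occurs only across a junction with an earlier neighbour, and each junction is counted at most once. If the nearest marks lie in the $j$-th and $j'$-th segments from that junction, then $\beta+\gamma_\pm\ge c\beta\sqrt{jj'}$. Uniformly in the times $\tau_e$, we obtain

$$\det(\beta+\Sigma)^{-3/2}\le C^m\prod_{i\in\mathcal S}(\beta j_i^0)^{-3/2}\prod_{i\ \rm open}(\beta j_i^-)^{-3/4}(\beta j_i^+)^{-3/4}.\tag{A3}$$

Here $j_i^0$ is the separation of the internal pair in segments, taken cyclically for a closed strand. The numbers $j_i^-,j_i^+\ge1$ locate the first and last marks from the respective ends.

We now sum over the positions of the marks in strand $i$. There are at most $(d_i+2)^2$ choices of the first and last marks. For open strands, $\sum_{j\le m_i}(\beta j)^{-3/4}\le Cm_i$, and the same bound holds if one mark carries the weights of both ends. An internal pair sums to at most $Cm_i\beta^{-3/2}$. This remains true if it carries both end weights, because one of $j_i^-,j_i^0,j_i^+$ is then at least $m_i/3$.

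Combining (A1)–(A3), a bond $ij$ costs $C\|v\|_1\beta m_im_j\le C\varepsilon t_it_j/\beta N$, and an internal pair costs $C\|v\|_1\beta^{-3/2}t_i\le C\varepsilon t_i$. The remaining factor of strand $i$ is at most $(d_i+2)^{2+(d_i+2)/2}\le C^{d_i+1}d_i!$. This proves (12).

**An additional pair.** For (20) we need a single bond with two distinct pairs $e,e'$. These still form a forest, so (A1) and (A2) apply. List $e'$ last, and use a tent at one of its marks that vanishes at the other three marks. The sum of $(\beta+s_{e'})^{-3/2}$ over the position of that mark is at most $C\beta^{-3/2}$. The other mark of $e'$ has at most $4/\beta$ positions. The additional factor is therefore $C\|v\|_1\beta\cdot\beta^{-5/2}\le C\varepsilon$.

## Appendix B: Derivation of the contact vertex

The contribution of a pair is the two-particle trace of the binary collision operator [23], $e^{-\beta H_2}-e^{-\beta(h_1+h_2)}$, against $A^{l-1}W\otimes A^{l'-1}W$. Applying Duhamel's formula twice turns it into

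$$-\int_0^\beta\!d\tau\,\mathrm{Tr}\big[v\,\mathcal K(\tau,0)\big]+\int_0^\beta\!dt\int_0^{\beta-t}\!d\tau\,\mathrm{Tr}\big[v\,e^{-tH_2}\,v\,\mathcal K(\tau,t)\big].\tag{B1}$$

Here $\mathcal K=G_l(\tau,t)\otimes G_{l'}(\tau,t)$, times the exchange operator in the Fock channel, and $G_l(\tau,t)$ is (21) with $\beta-\tau$ replaced by $\beta-\tau-t$.

Extend all kernels by zero outside the box, and put $\Gamma_l=|\lambda|^l\theta_l$. For $t\le\beta/2$, the eigenfunction expansion and (5) bound the kernel of $G_l$ by $C\Gamma_l$. They bound its Lipschitz constants by $C\Gamma_l/\sqrt\beta$ in space and by $C\Gamma_l/\beta$ in $t$. We measure errors in units of $\beta\|v\|_1\Gamma_l\Gamma_{l'}$, and set $\ell=\delta\sqrt\beta$. Then $\ell\ge2R$ and $\|v\|_1/\ell\le\delta$.

In free space, define

$$\mathsf m(t)=\langle v,e^{-t(-2\Delta+v)}v\rangle\le C\|v\|_1^2\,t^{-3/2}.$$

The zero-energy scattering solution $\psi$ obeys $(-2\Delta+v)(1-\psi)=v$ and $\int v\psi=g$. Hence

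$$\int_0^\infty\mathsf m(t)\,dt=\|v\|_1-g.\tag{B2}$$

We split the $t$ integral in (B1) into three ranges.

For $t>\beta/2$, the kernel of $e^{-tH_2}$ is at most $C\beta^{-3}$. The kernel of $G_l$ has $L^1$ norm at most $C\beta^{3/2}\Gamma_l+C|\lambda|^l$ in either variable, and $\sup|G_{l'}|\le C\Gamma_{l'}[\beta/(\beta-t)]^{3/2}$. If $l=1$, or symmetrically $l'=1$, these bounds and $\Gamma_1\asymp\beta^{-3/2}$ give an error $O(\|v\|_1/\sqrt\beta)$, since the $\tau$ interval has length $\beta-t$. If $l,l'\ge2$, both kernels are still bounded by $C\Gamma$, and the decay of $\mathsf m$ gives the same error.

For $\ell^2<t\le\beta/2$, the decay of $\mathsf m$ gives an error $O(\|v\|_1/\ell)$.

For $t\le\ell^2$, write $e^{-tH_2}$ as a path integral over the independent center-of-mass and relative motions. Discard the relative paths that reach the distance $\ell$. By the strong Markov property and the Green function $1/(8\pi|\mathbf r|)$, this costs $O(\|v\|_1/\ell)$. For the remaining paths, the walls matter only if the center of mass starts in a boundary layer of mean volume $O(\ell)$. Dropping the walls and the factor $e^{6\pi^2t}$ thus costs $O(\ell)$.

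Next, move all spatial arguments of $\mathcal K$ to the initial center of mass, set $t=0$ in $\mathcal K$, and extend the $\tau$ integral to $\beta$. This costs $O((R+\ell)/\sqrt\beta)$, and the same replacement applies to the first term of (B1). Finally, restore the discarded paths and extend the $t$ integral to infinity, at a cost $O(\|v\|_1/\ell)$.

All these errors are $O(\delta)$. By (B2), the remaining coefficient is $-\|v\|_1+(\|v\|_1-g)=-g$. This proves (22).
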